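\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rmk}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\QM}{\mathrm{QM}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Zaff}{Z^{\mathrm{aff},\alpha}_{\g}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\wt}{wt}

\title{Compactified Coulomb branch of a quiver and Kac--Moody Zastava from quasimaps}
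\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dong identified Mirkovi\'c's local projective space $Z^\alpha_{\kappa(Q)}$ with the compactified Coulomb branch $\bM^\alpha_Q$, and asked how the two compare with the Zastava of quasimaps outside type ADE. We answer this for every quiver $Q$ without loops and every $\alpha$. The space of based maps to the Kac--Moody flag scheme is open in $\bM^\alpha_Q$ and dense in each fiber over the Hilbert scheme. Its affinization is the Coulomb branch, and $\bM^\alpha_Q$ is recovered from an explicit filtration of its ring of functions. This proves the flatness conjecture of Braverman, Finkelberg and Gaitsgory in symmetric type. The affine part of $\bM^\alpha_Q$ maps onto the quasimap Zastava. This map is an isomorphism exactly when no imaginary root is $\le\alpha$. In all other cases the quasimap Zastava is not Noetherian.
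\end{abstract}

\section{Introduction}

\subsection{Zastava for a Kac--Moody algebra}
Let $Q=(I,E)$ be a finite quiver without loops and let $\g$ be its symmetric Kac--Moody algebra over $\C$. Denote the simple roots by $\alpha_i$ and the invariant form by $(\ ,\ )$, and put $q(\beta)=\frac12(\beta,\beta)$. Fix $\alpha=\sum n_i\alpha_i\in\mathbb N[I]$ and put $|\alpha|=\sum n_i$. Inequalities $\beta\le\alpha$ are coefficientwise. Let $\cH^\alpha$ be the Hilbert scheme of $I$-colored divisors of degree $\alpha$ on $\mathbb A^1$.

In finite type, Zastava spaces are finite dimensional varieties over $\cH^\alpha$ from which the loop Grassmannian can be rebuilt. For general $\g$ there are three candidates for them.

\subsection{Zastava from quasimaps}
The original construction \cite{FM} was extended to Kac--Moody algebras in \cite{BFG}. It gives the affine scheme $\QM^\alpha$ of based quasimaps of degree $\alpha$ from $\mathbb P^1$ to Kashiwara's flag scheme. Based maps form an open subscheme $\Map^\alpha$. The scheme $\QM^\alpha$ can be nonreduced already in type $A$ (see \cite{F}), so the affine Zastava is defined as $\Zaff=\QM^\alpha_{\mathrm{red}}$.

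\subsection{Compactified Coulomb branch and local projective space}
From the unframed gauge theory of $(Q,\alpha)$, Braverman, Finkelberg and Nakajima \cite{BFN1,BFN2} obtain the Coulomb branch, its positive version and a relative compactification:
\[
\cM^\alpha\subset\sM^\alpha\subset\bM^\alpha .
\]
The third candidate is Mirkovi\'c's local projective space $Z^\alpha_{\kappa(Q)}$ (see \cite{MYZ,D}). It is the closure of a family of products of $\mathbb P^1$'s in a projective bundle over $\cH^\alpha$. The main theorem of Dong \cite{D} is that $\bM^\alpha\cong Z^\alpha_{\kappa(Q)}$. The comparison with quasimaps beyond type ADE is posed there as an open question.

\subsection{Identification of the three constructions}
We prove two results, for all $Q$ and $\alpha$ as above.

The first (Theorem \ref{main}) adds a third term, built from based maps alone, to Dong's isomorphism:
\[
Z^\alpha_{\kappa(Q)}\cong\bM^\alpha\cong\Proj\bigoplus_{m\ge0}\cO(\Map^\alpha)_{\le m}\,t^m .
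\]
Here $\cO(\Map^\alpha)_{\le m}$ consists of the functions that are polynomials of degree $\le m$ in each residue of the map. Moreover $\Map^\alpha$ is open in $\bM^\alpha$ and dense in every fiber, and $\cM^\alpha=\Spec\cO(\Map^\alpha)$.

The second (Theorem \ref{main2}) decides the question for quasimaps. There is a canonical surjection $\phi:\sM^\alpha\to\Zaff$. \emph{It is an isomorphism if and only if no imaginary root is $\le\alpha$.} Otherwise $\Zaff$ is not Noetherian, so none of its compactifications can be $\bM^\alpha$. We also find the exact locus over which $\phi$ is an isomorphism.

The proofs match the following structures.
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
 & $\sM^\alpha$ & $\QM^\alpha$\\ \hline
regular fibers & abelian monopoles $c_a$ & residues $c_a$\\ \hline
derivation $\partial_i$ & bracket with $M_{\alpha_i}(1)$ & action of $e_i\in\g$\\ \hline
generators & $M_\beta(p)$ & coefficients of $\partial_{i_1}\cdots\partial_{i_k}P_j$\\ \hline
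their degrees & $\ge q(\beta)$ & $\ge1$\\ \hline
\end{tabular}
\end{center}
The first three rows produce $\phi$. The derivations $\partial_i$ integrate to a group action on both sides, and this group moves every based map to one with a regular divisor. So $\phi$ is an isomorphism over $\Map^\alpha$, with no need to know in advance that the quasimap side is flat or normal. The last row is the source of the obstruction, because imaginary roots have $q\le0$.

\subsection{Background and further directions}
In type ADE, the isomorphisms $\cM^\alpha\cong\Map^\alpha$ and $\sM^\alpha\cong\Zaff$ are due to \cite{BFN2}. In affine type, \cite[Theorem 3.22]{BFN2} and the discussion after it identify $\cM^\alpha$ with the affinization of $\Map^\alpha$. For other symmetric types that discussion is conditional on \cite[Conjecture 15.3]{BFG}. The affine type results of \cite{BF,BFN2} use the parabolic Uhlenbeck space in place of $\QM^\alpha$, so they do not conflict with Theorem \ref{main2}. Flatness of $\Map^\alpha\to\cH^\alpha$ was conjectured in \cite[Section 2]{BFG} and proved there in finite and affine type. Corollary \ref{flat} proves it in every symmetric type.

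Several ingredients are borrowed. The coordinates and their Poisson bracket go back to \cite{FKMM}, and the locality of quasimaps is in \cite{BFG}. Generating such coordinate rings by brackets with simple root elements is an idea from \cite{FR,KWWY}. The growth maps of $\sM^\alpha$ are due to Muthiah and Weekes \cite{MW1}. They also computed the limit Hilbert series by Hua's formula \cite{MW2} (see also \cite{JN}), which we use in Section \ref{real}. Their remark that the naive Borel Yangian need not surject onto the quantized Zastava is an algebraic counterpart of the negative half of Theorem \ref{main2}.

We do not treat non-symmetric Cartan matrices or quivers with loops, and we do not determine the nilradical of $\cO(\QM^\alpha)$. We also leave open whether $\Map^\alpha$ is the whole smooth locus of $\cM^\alpha$.

\section{Coulomb branch and local projective space}

\subsection{Coordinates over the regular part}
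Let $S=\bigsqcup_iS_i$ with $|S_i|=n_i$, and let $W=\prod_i\mathfrak S(S_i)$. For $a\in S_i$ put $\alpha_a=\alpha_i$. For $A\subset S$ put $A_i=A\cap S_i$ and $\wt A=\sum_{a\in A}\alpha_a$. Take variables $w_a,c_a$ for $a\in S$, and set
\[
\Lambda=\C[w]^W=\cO(\cH^\alpha),\qquad \Delta=\prod_{a\ne b}(w_a-w_b),
\]
\[
\cT^+=\C[w,\Delta^{-1}][c]\ \subset\ \cT=\C[w,\Delta^{-1}][c^{\pm1}].
\]
The \emph{regular part} of a scheme over $\cH^\alpha$ is the locus $\Delta\ne0$. We give $w_a$ weight $0$ and $c_a$ weight $\alpha_a$, and we give both degree $1$. For $\lambda\in\mathbb Z^S$ put
\[
r^\lambda=c^\lambda\prod_{i\in I}\ \prod_{a\ne b\in S_i}(w_a-w_b)^{\min(\lambda_a,\lambda_b)}
\prod_{(i\to j)\in E}\ \prod_{a\in S_i,\,b\in S_j}(w_a-w_b)^{-\min(\lambda_a,\lambda_b)}.
\]
When $\lambda$ is the indicator function of $A\subset S$, we write $x^A$ for $r^\lambda$. It involves only the variables indexed by $A$, and its degree is $q(\wt A)$. For $\lambda\ge0$ we have $r^\lambda=\prod_{k\ge1}x^{\{a\,:\,\lambda_a\ge k\}}$.

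A \emph{dressing} of weight $\beta\le\alpha$ is a $W$-equivariant family $p=(p_A)_{\wt A=\beta}$ of polynomials in $w$. Equivalently, it is a function on the scheme $Gr^\beta\cong\cH^\beta\times\cH^{\alpha-\beta}$ of divisors of degree $\alpha$ with a subdivisor of degree $\beta$. The corresponding monopole operator is
\[
M_\beta(p)=\sum_{\wt A=\beta}p_Ax^A .
\]
In particular $M_{\alpha_i}(1)=\sum_{a\in S_i}c_a$ and $M_\alpha(1)=x^S$.

\subsection{The Coulomb branch algebra}
Let $G=\prod_iGL(n_i)$, and let $\mathcal R\supset\mathcal R^+\supset\mathcal R^+_{\le m}$ be the space of triples of the gauge theory, its positive part, and the part over coweights with entries in $[0,m]$. Their $G_\cO$-equivariant homology groups are denoted $\cA\supset\cA^+\supset F_m$. Then
\[
\cM^\alpha=\Spec\cA,\qquad\sM^\alpha=\Spec\cA^+,\qquad\bM^\alpha=\Proj\bigoplus_mF_mt^m .
\]
For $\lambda$ dominant, write $\mu\preceq\lambda$ if the dominant $W$-conjugate of $\mu$ is at most $\lambda$ in the dominance order of $G$. We use the following known description; see \cite[Sections 5, 6]{BFN1}, \cite[Section 3(ii), Appendix A]{BFN2}, and also \cite{D,MW1}.

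\begin{theorem}\label{bfn}
a) $\cA$ is a finitely generated normal domain, and $\Lambda\subset\cA\subset\cA[\Delta^{-1}]=\cT^W$. It is closed under the Poisson bracket
\[
\{w_a,w_b\}=0,\qquad\{w_a,c_b\}=\delta_{ab}c_b,\qquad\{c_a,c_b\}=(\alpha_a,\alpha_b)\frac{c_ac_b}{w_a-w_b}\quad(a\ne b).
\]
b) $F_1$ is spanned by the $M_\beta(p)$ with $0\le\beta\le\alpha$. It generates $\cA^+$, and $\cA=\cA^+[1/x^S]$.

\noindent c) There is a decomposition $\cA=\bigoplus_{\lambda\text{ dominant}}\cA_\lambda$ into bigraded $\Lambda$-modules with the following properties. Elements of $\cA_\lambda$ involve only monomials $c^\mu$ with $\mu\preceq\lambda$. Taking the $c^\lambda$-term is an isomorphism $\cA_\lambda\cong\C[w]^{W_\lambda}r^\lambda$. The algebra $\cA^+$ is the sum of the $\cA_\lambda$ with $\lambda\ge0$, and $F_m$ is the sum of those with $\lambda\in[0,m]^S$.
\end{theorem}

\begin{rmk}
In terms of the shift operators $\mathsf u_a$ of \cite{BFN2}, for $a\in S_i$ we have
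\[
c_a=\mathsf u_a\prod_{i\to j}\prod_{b\in S_j}(w_a-w_b)\Big/\prod_{b\in S_i\setminus a}(w_a-w_b).
\]
The bracket comes from $\{w_a,\mathsf u_b\}=\delta_{ab}\mathsf u_b$ and $\{\mathsf u_a,\mathsf u_b\}=0$. Other sign or orientation conventions multiply $M_\beta(p)$ by a sign depending only on $\beta$. Part c) is obtained by splitting the filtration by $G_\cO$-orbits, whose quotients are free $\Lambda$-modules.
\end{rmk}

If $\lambda$ is maximal among the nonzero components of $h\in\cA$, then $c^\lambda$ occurs in $h$. Hence
\begin{equation}\label{filt}
\cA^+=\cA\cap\cT^+,\qquad F_m=\{h\in\cA^+:\ \deg_{c_a}h\le m\text{ for all }a\}.
\end{equation}
In particular $\cA^+[\Delta^{-1}]=(\cT^+)^W$. The modules $F_m$ and $F_m/F_{m-1}$ are free over $\Lambda$. So $\bM^\alpha$ and its boundary $\bM^\alpha\setminus\sM^\alpha$ are flat and projective over $\cH^\alpha$. The fibers of $\bM^\alpha$ are therefore of pure dimension $|\alpha|$, and those of the boundary have smaller dimension. Thus $\sM^\alpha$ is dense in every fiber.

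All we need about the local projective space is the following.

\begin{theorem}[Dong \cite{D}]\label{dong}
There is a canonical isomorphism $\bM^\alpha\cong Z^\alpha_{\kappa(Q)}$ over $\cH^\alpha$.
\end{theorem}

\subsection{Locality and growth}
Let $\alpha=\alpha'+\alpha''$ and $S=S'\sqcup S''$. The subscript $disj$ denotes the locus where the two divisors are disjoint after forgetting colors. The addition map $(\cH^{\alpha'}\times\cH^{\alpha''})_{disj}\to\cH^\alpha$ is \'etale.

\begin{lemma}\label{locM}
a) The identity on the variables $w_a,c_a$ gives an isomorphism
\[
\sM^\alpha\times_{\cH^\alpha}(\cH^{\alpha'}\times\cH^{\alpha''})_{disj}\cong(\sM^{\alpha'}\times\sM^{\alpha''})_{disj}.
\]
b) Setting $c_a=0$ for $a\in S''$ gives a \emph{growth map} $\sM^{\alpha'}\times\cH^{\alpha''}\to\sM^\alpha$. Its restriction to $\sM^{\alpha'}\times\{\alpha''\cdot0\}$ is a closed embedding.
\end{lemma}
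\begin{proof}
a) By flatness, both coordinate rings are subrings of $\cT$. A subdivisor of a disjoint sum is a pair of subdivisors. So $Gr^\beta$ pulls back to $\bigsqcup_{\beta'+\beta''=\beta}(Gr^{\beta'}\times Gr^{\beta''})_{disj}$. On each piece, $x^{A'\sqcup A''}/x^{A'}x^{A''}$ is an invertible function, being a product of powers of resultants of disjoint divisors. Hence the pullback of $F_1$ is spanned over the base by the products $M_{\beta'}(p')M_{\beta''}(p'')$. Apply Theorem \ref{bfn}b).

b) The substitution sends $M_\beta(p)$ to $\sum_{A\subset S'}p_Ax^A$, which lies in $\cO(\sM^{\alpha'})\otimes\cO(\cH^{\alpha''})$. Every dressing for $\alpha'$ comes from one for $\alpha$ by setting $w_a=0$ for $a\in S''$. This gives the second claim.
\end{proof}

\subsection{Locally nilpotent derivations}
Put $\partial_i=\{M_{\alpha_i}(1),\cdot\,\}$. Explicitly,
\begin{equation}\label{der}
\partial_iw_a=\begin{cases}-c_a&a\in S_i,\\0&a\notin S_i,\end{cases}
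\qquad
\partial_ic_a=-(\alpha_i,\alpha_a)\,c_a\sum_{b\in S_i\setminus a}\frac{c_b}{w_a-w_b}.
\end{equation}

\begin{lemma}\label{nilp}
The derivation $\partial_i$ preserves $\cA^+$, is locally nilpotent on it, and kills $x^S$.
\end{lemma}
\begin{proof}
It preserves $\cA$ and $\cT^+$, hence $\cA^+$ by (\ref{filt}). Up to sign, $x^S$ equals $\prod_ac_a\prod_{\{a,b\}}(w_a-w_b)^{(\alpha_a,\alpha_b)}$. By (\ref{der}) the logarithmic derivatives of these two products cancel.

For local nilpotence we may assume $n_i>0$. The derivation has weight $\alpha_i$ and degree $0$. So it suffices to show that, for fixed $\beta$, the lowest degree of $\cA^+$ in weight $\beta+k\alpha_i$ tends to infinity with $k$. This weight space is spanned over $\Lambda$ by products $M_{\beta_1}(p_1)\cdots M_{\beta_m}(p_m)$ with $0<\beta_j\le\alpha$, and such a product has degree at least $\sum_jq(\beta_j)$. Here $m\ge k/n_i$. All but at most $|\beta|$ of the $\beta_j$ are multiples of $\alpha_i$, and these have $q(\beta_j)\ge1$. The other terms are bounded below, since $\beta_j\le\alpha$.
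\end{proof}

Let $\Gamma$ be the free product of copies of $(\C,+)$ indexed by $I$. It acts on $\sM^\alpha$ through the automorphisms $\exp(t\partial_i)$.

\subsection{A dimension lemma}
\begin{lemma}\label{dim}
Let $\alpha\ne0$. In the fiber of $\sM^\alpha$ over $\alpha\cdot0$, the common zero locus of the $M_{\alpha_i}(1)$, $i\in I$, has dimension at most $|\alpha|-1$.
\end{lemma}
\begin{proof}
Let $\bar\cA$ be the coordinate ring of this locus, graded by the height of the weight. It is finitely generated, and its part of height $0$ is $\C$.

Call a dominant $\lambda\ge0$ \emph{peaked} if there is $a$ with $\lambda_a\ge2$ and $\lambda_a\ge\lambda_b+2$ for all $b\ne a$. In this case let $\mu$ be obtained from $\lambda$ by lowering $\lambda_a$ by one. Then $\mu\ge0$ is dominant, $W_\mu=W_\lambda$ and $r^\lambda=c_ar^\mu$. For $h\in\cA_\mu$, the product $hM_{\alpha_a}(1)$ involves only exponents $\preceq\lambda$. Its $c^\lambda$-term is $c_a$ times the $c^\mu$-term of $h$. By Theorem \ref{bfn}c), the image of $\cA_\lambda$ in $\bar\cA$ thus lies in the image of $\sum_{\nu\prec\lambda}\cA_\nu$.

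By induction, $\bar\cA$ is spanned by the images of the $\cA_\lambda$ with $\lambda$ not peaked. Each image has dimension at most $|W|$. There are $O(m^{|\alpha|-1})$ such $\lambda$ with $\sum\lambda_a\le m$. This bounds the growth of $\bar\cA$, and hence its Krull dimension.
\end{proof}

\section{Zastava from quasimaps}

\subsection{Based quasimaps}
Let $e_i,f_i$ be the Chevalley generators of $\g$. For $\lambda\in\sum\mathbb N\varpi_i$, let $V_\lambda$ be the irreducible module of highest weight $\lambda$, and let $V_\lambda^\vee$ be its restricted dual. The Cartan product makes $\mathcal V=\bigoplus_\lambda V^\vee_\lambda$ an algebra, generated by the spaces $V_i^\vee=V_{\varpi_i}^\vee$. Fix highest weight vectors $v_i\in V_i$, and let $\delta_i\in V_i^\vee$ be the dual weight vectors. The following is the definition of \cite[Section 2]{BFG}, written out for $\mathbb P^1$ based at $\infty$.

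\begin{defi}
For a $\C$-algebra $B$, a $B$-point of $\QM^\alpha$ is an algebra homomorphism $\sigma:\mathcal V\to B[z]$ such that $P_i=\sigma(\delta_i)$ is monic of degree $n_i$, and $\deg\sigma(\xi)<n_i$ for all weight vectors $\xi\in V_i^\vee$ of other weights. The open subscheme $\Map^\alpha$ is the locus where, for each $i$, the polynomials in $\sigma(V_i^\vee)$ have no common zero.
\end{defi}

The scheme $\QM^\alpha$ is affine, and the $P_i$ define a map $\QM^\alpha\to\cH^\alpha$. Put $P=\prod_iP_i$ and $R_i=\sigma(\delta_i\circ e_i)$.

Let $N$ be the pro-unipotent group with Lie algebra $\prod_{\gamma>0}\g_{-\gamma}$. Its ring of functions is the graded dual of $U(\mathfrak n^-)$. The surjection $U(\mathfrak n^-)\to V_\lambda$ is bijective in any given weight for large $\lambda$ \cite[Corollary 10.4]{K2}. Therefore, inverting the $\delta_i$ in $\mathcal V$ gives $\cO(N)[\delta_i^{\pm1}]$, with $\xi\in V_i^\vee$ going to $\delta_i\cdot\xi(uv_i)$.

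Let $\KK_-\subset B[z,P^{-1}]$ be the non-unital ring of fractions vanishing at $\infty$. We see that a quasimap is the same as
\begin{equation}\label{loop}
(P_i)_{i\in I}\ \text{ and }\ u\in N(\KK_-)\ \text{ such that each $P_iuv_i$ has coordinates in $B[z]$.}
\end{equation}
The $f_i$-coordinate is a character $\chi_i:N\to\mathbb G_a$, and $\chi_i(u)=R_i/P_i$.

The \emph{growth map} $\QM^{\alpha'}\times\cH^{\alpha''}\to\QM^{\alpha'+\alpha''}$ sends $((P_i),u,(D_i))$ to $((P_iD_i),u)$. For fixed $(D_i)$ it is a closed embedding. The \emph{defect} of a quasimap over a field is the colored divisor $(D_i)$, where $D_i=\gcd\sigma(V_i^\vee)$. By (\ref{loop}), a quasimap whose defect has degree $\gamma$ is obtained by growth from a unique map of degree $\alpha-\gamma$.

\subsection{Locality and the regular part}
The next lemma is essentially in \cite[Section 2]{BFG}. We include a proof because we need it on the level of schemes.

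\begin{lemma}\label{locQ}
a) There is an isomorphism
\[
\QM^\alpha\times_{\cH^\alpha}(\cH^{\alpha'}\times\cH^{\alpha''})_{disj}\cong(\QM^{\alpha'}\times\QM^{\alpha''})_{disj}
\]
under which the defects add and the functions $\chi_i(u)$ add.

\noindent b) $\cO(\QM^\alpha)[\Delta^{-1}]=(\cT^+)^W$, where
\begin{equation}\label{res}
P_i=\prod_{a\in S_i}(z-w_a),\qquad\frac{R_i}{P_i}=\sum_{a\in S_i}\frac{c_a}{z-w_a}.
\end{equation}
Over the regular part, $\Map^\alpha$ is the locus where all the residues $c_a$ are nonzero.
\end{lemma}
\begin{proof}
a) Let $\OO$ be the $P$-adic completion of $B[z]$, and let $\KK=\OO[P^{-1}]=\OO\oplus\KK_-$. By induction on the height of roots, the product map $N(\OO)\times N(\KK_-)\to N(\KK)$ is bijective. So $u$ in (\ref{loop}) may be replaced by a coset in $N(\OO)\backslash N(\KK)$ such that each $P_iuv_i$ has coordinates in $\OO$. The ideal generated by these coordinates, and the class of $\chi_i(u)$ in $\KK/\OO$, depend only on the coset. For a disjoint sum of divisors, $\OO$ and $\KK$ split as products of two rings, and all these data split with them.

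b) By a) it suffices to treat $\alpha=\alpha_i$. For $j\ne i$ we then have $P_j=1$, so $uv_j=v_j$. Hence each component $x\in\g_{-\gamma}\otimes\KK_-$ of $\log u$ kills $v_j$. For $y\in\g_\gamma$ we have $yxv_j=(y,x)(\varpi_j,\gamma)v_j$. As the form pairs $\g_\gamma$ and $\g_{-\gamma}$ perfectly, $x=0$ whenever $\alpha_j$ occurs in $\gamma$. Thus $u=\exp(cf_i/(z-w))$ with $c,w\in B$. Conversely such $u$ satisfies (\ref{loop}), since $f_i^2v_i=0$. It defines a map exactly when $c$ is invertible.
\end{proof}

\subsection{The action of the Chevalley generators}
The operator $\xi\mapsto\xi\circ e_i$ is a locally nilpotent derivation of $\mathcal V$. Its exponential preserves the conditions defining $\QM^\alpha$. So $\Gamma$ acts on $\QM^\alpha$. The action preserves the span of $\sigma(V_j^\vee)$, hence the defect, and it commutes with growth.

Denote the corresponding derivation of $\cO(\QM^\alpha)$ again by $\partial_i$, so that $\partial_i\sigma(\xi)=\sigma(\xi\circ e_i)$. Neither $\varpi_j-\alpha_i$ for $j\neq i$ nor $\varpi_i-2\alpha_i$ is a weight of the relevant fundamental module. Therefore
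\begin{equation}\label{simple}
\partial_iP_i=R_i,\qquad\partial_iR_i=0,\qquad\partial_iP_j=0\quad(j\ne i).
\end{equation}
Since $V_j$ is irreducible, the functionals $\delta_j\circ e_{i_1}\cdots e_{i_k}$ span $V_j^\vee$. Hence
\begin{equation}\label{gen}
\text{the polynomials }\ \partial_{i_1}\cdots\partial_{i_k}P_j\ \ (k\ge0)\ \text{ span }\ \sigma(V_j^\vee).
\end{equation}
In particular their coefficients generate $\cO(\QM^\alpha)$.

\begin{lemma}\label{match}
In the coordinates (\ref{res}), the derivation $\partial_i$ of $\cO(\QM^\alpha)$ is given by (\ref{der}).
\end{lemma}
\begin{proof}
The derivation extends uniquely to the \'etale extension $\cT^+$ of $(\cT^+)^W$. The formula for $\partial_iw_a$ follows from (\ref{simple}). Also $\partial_i(R_i/P_i)=-(R_i/P_i)^2$, and taking residues gives the formula for $\partial_ic_a$ when $a\in S_i$.

Let $a\in S_j$ with $j\ne i$. Then $\partial_ic_a$ is the residue at $w_a$ of $\partial_i(R_j/P_j)=\delta_j(e_je_iuv_j)$. By the proof of Lemma \ref{locQ}, we can write $u=g\exp(c_af_j/(z-w_a))$ with $g$ regular at $w_a$. Here $\chi_i(g)=R_i/P_i$. So the residue is
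\[
c_a\,\delta_j\big(e_je_i\,g(w_a)f_jv_j\big)=c_a\frac{R_i(w_a)}{P_i(w_a)}\,\delta_j(e_je_if_if_jv_j)=-(\alpha_i,\alpha_j)\,c_a\sum_{b\in S_i}\frac{c_b}{w_a-w_b}.\qedhere
\]
\end{proof}

\subsection{A transversality lemma}
The following is a version of the Bertini--Kleiman theorem. It needs no finiteness or smoothness assumption.

\begin{lemma}\label{trans}
Let $K\supset\C$ be an algebraically closed field, $y\in\Map^\alpha(K)$ and $0\ne D\in K[z]$. There is $g\in\Gamma$ such that the polynomial $P$ of $gy$ is squarefree and prime to $D$.
\end{lemma}
\begin{proof}
Let $\mathfrak p\subset\cO(\QM^\alpha)\otimes K$ be the ideal of functions vanishing on the orbit $\Gamma y$. Any two elements of $\Gamma$ lie in one family $\exp(t_1\partial_{i_1})\cdots\exp(t_k\partial_{i_k})$ with $t\in\C^k$. Functions restrict to polynomials in $t$ along such a family, so $\mathfrak p$ is prime. It is $\Gamma$-stable, hence stable under all $\partial_i$. Let $L$ be an algebraic closure of its residue field. The $K$-linear derivations $\partial_i$ extend uniquely to $L$, and the kernel of each is algebraically closed in $L$.

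Suppose that the lemma fails. Then $\Delta\cdot\mathrm{Res}(P,D)\in\mathfrak p$. So $P\in L[z]$ has a root $x$ which is multiple or is a root of $D$. We claim that $\partial_ix=0$ for every $i$.
\begin{itemize}
\item If $D(x)=0$, then $x\in K$.
\item If $P_j(x)=0$ for some $j\ne i$, then $x$ is algebraic over $\ker\partial_i$, by (\ref{simple}).
\item Otherwise $x$ is a multiple root of $P_i$. Applying $\partial_i$ to $P_i(x)=0$ gives $R_i(x)=0$. If $R_i\ne0$, then $x$ is algebraic over $\ker\partial_i$, because $\partial_iR_i=0$. If $R_i=0$, the same holds because $\partial_iP_i=0$.
\end{itemize}
This proves the claim. Now choose $j$ with $P_j(x)=0$. Differentiating repeatedly, we get $(\partial_{i_1}\cdots\partial_{i_k}P_j)(x)=0$ for all $i_1,\dots,i_k$. By (\ref{gen}), $x$ is a common zero of $\sigma(V_j^\vee)$, so the point $\mathfrak p$ is not a map. But $\mathfrak p$ specializes to $y$ and $\Map^\alpha$ is open. This is a contradiction.
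\end{proof}

\section{Identification of $\bM^\alpha$ with a compactification of $\Map^\alpha$}
Let $\cO(\Map^\alpha)_{\le m}$ be the space of functions on $\Map^\alpha$ whose restriction to the regular part is a polynomial in the residues $c_a$, of degree at most $m$ in each of them.

\begin{theorem}\label{main}
Let $Q$ be any quiver without loops and let $\alpha\in\mathbb N[I]$.

\noindent a) The coordinates $w_a,c_a$ define an open embedding $\Map^\alpha\hookrightarrow\bM^\alpha$ over $\cH^\alpha$. Its image is dense in every fiber.

\noindent b) The image lies in $\cM^\alpha$, and its complement there has codimension at least $2$. Hence $\cM^\alpha=\Spec\cO(\Map^\alpha)$.

\noindent c) There are canonical isomorphisms over $\cH^\alpha$
\[
Z^\alpha_{\kappa(Q)}\cong\bM^\alpha\cong\Proj\bigoplus_{m\ge0}\cO(\Map^\alpha)_{\le m}\,t^m .
\]
\end{theorem}

\subsection{The comparison map}
\begin{lemma}\label{phi}
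The identification of the regular parts extends to a morphism $\phi:\sM^\alpha\to\QM^\alpha$ over $\cH^\alpha$. It commutes with $\Gamma$, with locality, with growth and with translations of $\mathbb A^1$. It is an isomorphism over $\Map^\alpha$, and it is surjective on $K$-points for every algebraically closed $K\supset\C$.
\end{lemma}
\begin{proof}
By Lemmas \ref{locQ} and \ref{match}, the homomorphism $\cO(\QM^\alpha)\to(\cT^+)^W=\cA^+[\Delta^{-1}]$ commutes with the $\partial_i$. The coefficients of $P_j$ go to $\Lambda\subset\cA^+$, and $\cA^+$ is stable under the $\partial_i$. By (\ref{gen}), the whole image lies in $\cA^+$. This defines $\phi$, and $\phi$ is $\Gamma$-equivariant.

The other compatibilities are equalities of morphisms from a reduced scheme to a separated one. So they can be checked on the dense open set where the total divisor is regular. There they follow from (\ref{res}).

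The map $\phi$ is an isomorphism over the regular part, hence over all its $\Gamma$-translates. By Lemma \ref{trans}, these translates cover $\Map^\alpha$. Finally, every $K$-point of $\QM^\alpha$ is obtained by growth from a map of some degree $\alpha-\gamma$. That map lifts to $\sM^{\alpha-\gamma}$, and we apply the growth map of Lemma \ref{locM} to the lift.
\end{proof}

From now on we regard $\Map^\alpha$ as an open subscheme of $\sM^\alpha$.

\subsection{Fibers of the comparison map}
Let $o^\gamma\in\QM^\gamma$ be the quasimap with $u=1$ and divisor $\gamma\cdot0$. Let $Y^\gamma\subset\sM^\gamma$ be the fiber of $\phi$ over $o^\gamma$. The function $M_{\alpha_i}(1)$ is a coefficient of $R_i$, so it vanishes on $Y^\gamma$. Lemma \ref{dim} gives
\begin{equation}\label{Y}
\dim Y^\gamma\le|\gamma|-1\qquad(\gamma\ne0).
\end{equation}

\begin{lemma}\label{fiber}
Let $y\in\QM^\alpha(\C)$ have defect $\sum_k\gamma_kx_k$, with distinct points $x_k$, and put $\gamma=\sum_k\gamma_k$. \'Etale locally near $y$, the map $\phi$ is the product of the identity of $\Map^{\alpha-\gamma}$ and the maps $\sM^{\gamma_k}\to\QM^{\gamma_k}$ near $o^{\gamma_k}$. In particular $\phi^{-1}(y)\cong\prod_kY^{\gamma_k}$.
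\end{lemma}
\begin{proof}
By Lemma \ref{trans}, after moving $y$ by $\Gamma$, the divisor of the underlying map avoids the points $x_k$. Apply locality to $\alpha=(\alpha-\gamma)+\sum_k\gamma_k$. The first factor of $y$ has no defect. The factor at $x_k$ has degree $\gamma_k$ and defect $\gamma_kx_k$, so it is a translate of $o^{\gamma_k}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}
a) Lemma \ref{phi} gives the open embedding. Fix $D\in\cH^\alpha(\C)$. It has finitely many subdivisors $D'$. Let $D'$ have degree $\gamma\ne0$. The quasimaps over $D$ with defect $D'$ form a copy of the fiber of $\Map^{\alpha-\gamma}$ over $D-D'$. This fiber is open in a fiber of $\sM^{\alpha-\gamma}$, so its dimension is at most $|\alpha|-|\gamma|$. By Lemma \ref{fiber} and (\ref{Y}), its preimage under $\phi$ has dimension at most $|\alpha|-1$.

The fiber of $\sM^\alpha$ over $D$ has pure dimension $|\alpha|$. So $\Map^\alpha$ is dense in it, and therefore in the fiber of $\bM^\alpha$.

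b) We have $\cM^\alpha=\{x^S\ne0\}\subset\sM^\alpha$. Over the regular part, both $\cM^\alpha$ and $\Map^\alpha$ are the locus where all $c_a\ne0$. The function $x^S$ is $\Gamma$-invariant by Lemma \ref{nilp}, and every map has a regular $\Gamma$-translate. Hence $\Map^\alpha\subset\cM^\alpha$.

The complement lies over the divisor $\Delta=0$, and by a) its fibers have dimension at most $|\alpha|-1$. So it has codimension at least $2$. Since $\cM^\alpha$ is normal, $\cO(\Map^\alpha)=\cA$.

c) By b) and (\ref{filt}), $\cO(\Map^\alpha)_{\le m}=F_m$. The first isomorphism is Theorem \ref{dong}.
\end{proof}

\begin{cor}\label{flat}
For every symmetric Kac--Moody algebra, the map $\Map^\alpha\to\cH^\alpha$ is flat, with fibers of pure dimension $|\alpha|$. Taking closures identifies the irreducible components of each fiber with those of the corresponding fiber of $Z^\alpha_{\kappa(Q)}$.
\end{cor}
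\begin{proof}
By Theorem \ref{main}, $\Map^\alpha$ is open and fiberwise dense in the flat family $\bM^\alpha\cong Z^\alpha_{\kappa(Q)}$.
\end{proof}

\section{Comparison of $\sM^\alpha$ and $\Zaff$}
Since $\phi$ is surjective and $\sM^\alpha$ is reduced, the kernel of $\phi^*$ is the nilradical. So $\cO(\Zaff)$ is the subalgebra of $\cA^+$ generated by the coefficients of the polynomials (\ref{gen}). The coefficient of $z^{n_j-r}$ in $\partial_{i_1}\cdots\partial_{i_k}P_j$ has weight $\alpha_{i_1}+\dots+\alpha_{i_k}$ and degree $r$. Thus $\cO(\Zaff)$ is generated by homogeneous elements of \emph{positive} degree, and these generate the ideal of $o^\alpha$.

\begin{theorem}\label{main2}
a) The following are equivalent:
\begin{itemize}
\item[(i)] no imaginary positive root of $\g$ is $\le\alpha$;
\item[(ii)] $\phi:\sM^\alpha\to\Zaff$ is an isomorphism;
\item[(iii)] $\Zaff$ is Noetherian.
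\end{itemize}
In particular, (ii) holds for all $\alpha$ exactly when every component of $Q$ has type ADE.

\noindent b) Let $y\in\Zaff(\C)$ have defect $\sum_k\gamma_kx_k$, with distinct $x_k$. If no imaginary positive root is $\le\gamma_k$ for any $k$, then $\phi$ is an isomorphism over a neighborhood of $y$. Otherwise $\dim\phi^{-1}(y)>0$.
\end{theorem}

Condition (i) holds in many cases of infinite type, for example when $Q$ is any tree and all $n_i\le1$.

\begin{rmk}
Here is the smallest case where (i) fails. Let $Q$ have two vertices joined by two arrows, and let $\alpha=\alpha_1+\alpha_2$. Put $w=w_1-w_2$ and $s=x^S$. Then
\[
\cA^+=\C[w_1,w,c_1,c_2,s]/(c_1c_2-sw^2).
\]
From (\ref{der}) we get $\partial_1w=-c_1$, $\partial_2w=c_2$, $\partial_2c_1=2sw=-\partial_1c_2$ and $\partial_ic_i=\partial_is=0$. Hence
\[
\cO(\Zaff)=\C[w_1,\ s^kw,\ s^kc_1,\ s^kc_2\ :\ k\ge0].
\]
This ring does not contain $s$, and $\phi$ contracts the lines $\{w=c_1=c_2=0,\ w_1=\mathrm{const}\}$.
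\end{rmk}

\subsection{When an imaginary root is $\le\alpha$}
\begin{lemma}\label{imag}
If some imaginary positive root is $\le\alpha$, then $\dim Y^\alpha>0$ and $\Zaff$ is not Noetherian.
\end{lemma}
\begin{proof}
Let $\theta$ be the minimum of $q(\beta)/|\beta|$ over $0<\beta\le\alpha$, attained at $\beta_0$. Imaginary roots have $q\le0$, so $\theta\le0$. Define a new grading of $\cA^+$ by $\deg'=\deg-\theta\,|\wt|$. All $M_\beta(p)$ have $\deg'\ge0$, so this grading is nonnegative. The generators of $\cO(\Zaff)$ have $\deg'>0$. Hence $\cO(Y^\alpha)$ surjects onto the subring $\deg'=0$ of $\cA^+$. That subring contains $M_{\beta_0}(1)$, which has nonzero weight and is therefore transcendental over $\C$. So $\dim Y^\alpha>0$.

Suppose that $\Zaff$ is Noetherian. Its ring is positively graded with degree $0$ part $\C$, so it is finitely generated. Thus $\Zaff$ is an irreducible variety of dimension $2|\alpha|$. The map $\phi$ is an isomorphism over the union $U$ of $\Map^\alpha$ and the regular part.

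The complement of $U$ is covered by the images of the irreducible varieties $\Map^{\alpha-\gamma}\times\cH^\gamma$ with $\gamma\ne0$, of dimension $2|\alpha|-|\gamma|$. For $|\gamma|=1$, the general point of this variety has a regular total divisor and so maps into $U$. Hence the complement of $U$ has codimension at least $2$. It follows that $\cO(U)$, which contains $\cA^+$, lies in the normalization of $\cO(\Zaff)$. Then $\phi$ is finite, contradicting $\dim Y^\alpha>0$.
\end{proof}

\subsection{When no imaginary root is $\le\alpha$}\label{real}
We compare Hilbert series in the limit of large degree. Let $Z^\infty$ be the scheme whose $B$-points are the tuples
\[
p_i\in1+z^{-1}B[[z^{-1}]]\quad(i\in I),\qquad u\in N(z^{-1}B[[z^{-1}]]).
\]
Its ring of functions is polynomial. For each $r\ge1$ it has $|I|$ generators of weight $0$ and degree $r$, and $\dim\g_\gamma$ generators of weight $\gamma>0$ and degree $r$.

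Expansion at $\infty$, with $p_i=P_i/z^{n_i}$, defines a map $\QM^\alpha\to Z^\infty$. Composing with $\phi$ gives a homomorphism $\psi_\alpha:\cO(Z^\infty)\to\cO(\sM^\alpha)$, whose image lies in $\cO(\Zaff)$. It is bigraded, as one sees on the coefficients of the series $p_j\,\xi(uv_j)$, which generate $\cO(Z^\infty)$. For $\alpha'\ge\alpha$, adding defect at $0$ does not change $p_i$ or $u$. So $\psi_\alpha$ is the composition of $\psi_{\alpha'}$ with the bigraded surjection $\cO(\sM^{\alpha'})\to\cO(\sM^\alpha)$ of Lemma \ref{locM}b).

\begin{lemma}\label{dense}
On each bigraded piece of $\cO(Z^\infty)$, the map $\psi_{\alpha'}$ is injective for large $\alpha'$.
\end{lemma}
\begin{proof}
The piece is finite dimensional, and the kernels decrease as $\alpha'$ grows. Since $\phi$ is surjective, it suffices to show that a function vanishing on all $\QM^{\alpha'}(\C)$ is zero. For some $m$, the function depends only on the $p_i$ modulo $z^{-m}$ and on the image of $u$ in $N_m(\C[z^{-1}]/z^{-m})$. Here $N_m$ is the quotient of $N$ by the root spaces of height $>m$. We show that every such truncation comes from a quasimap.

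The Lie algebra of the unipotent group $N_m(\C[z^{-1}]/z^{-m})$ is generated by the $f_iz^{-r}$ with $r\ge0$. So the group is generated by the elements $\exp(hf_i)$ with $h\in\C[z^{-1}]$. Lift the given truncation of $u$ to a finite product $u_1$ of such elements, and put $u=u_1\cdot u_1(\infty)^{-1}$. This has the same truncation and satisfies $u(\infty)=1$. As the $f_i$ are locally nilpotent, $uv_j\in V_j\otimes\C[z^{-1}]$ for all $j$. Choose $p_j\in\C[z^{-1}]$ with the given truncations. For large $n$, the data $P_j=z^np_j$ and $u$ satisfy (\ref{loop}).
\end{proof}

For $\gamma=\sum k_i\alpha_i$ put $(t)_\gamma=\prod_i\prod_{r=1}^{k_i}(1-t^r)$. Let $A_\gamma$ be the Kac polynomial, which counts absolutely indecomposable representations of $Q$ of dimension $\gamma$ over finite fields. Hua's formula \cite[Theorem 4.9]{H}, in the form used in \cite{MW2}, states that
\begin{equation}\label{hua}
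\sum_{\beta_1\ge\beta_2\ge\cdots}\ \prod_{k\ge1}\frac{t^{q(\beta_k)}X^{\beta_k}}{(t)_{\beta_k-\beta_{k+1}}}
=\operatorname{Exp}\Big(\frac{t}{1-t}\sum_{\gamma>0}A_\gamma(t^{-1})X^\gamma\Big).
\end{equation}
The sum is over eventually zero sequences in $\mathbb N[I]$, and $\operatorname{Exp}$ is the plethystic exponential. By Kac's theorem \cite{K1}, $A_\gamma=1$ if $\gamma$ is a real root and $A_\gamma=0$ if $\gamma$ is not a root.

\begin{lemma}\label{onto}
If no imaginary positive root is $\le\alpha$, then $\psi_\alpha$ is surjective.
\end{lemma}
\begin{proof}
Fix a weight $\beta\le\alpha$ and a degree $d$. A dominant $\lambda\ge0$ for $\alpha'$ corresponds to the sequence $\beta_k=\wt\{a:\lambda_a\ge k\}$, with $\beta_0=\alpha'$. The space $\C[w]^{W_\lambda}r^\lambda$ has Hilbert series
\[
\frac1{(t)_{\alpha'-\beta_1}}\prod_{k\ge1}\frac{t^{q(\beta_k)}X^{\beta_k}}{(t)_{\beta_k-\beta_{k+1}}}.
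\]
By Theorem \ref{bfn}c), the Hilbert series of $\cO(\sM^{\alpha'})$ is therefore bounded coefficientwise by $\prod_{r\ge1}(1-t^r)^{-|I|}$ times the series (\ref{hua}).

The coefficient of $X^\beta$ in (\ref{hua}) involves only the $A_\gamma$ with $\gamma\le\beta$. By hypothesis, $A_\gamma=\dim\g_\gamma$ for these $\gamma$. So in weight $\beta$ our bound is the Hilbert series of $\cO(Z^\infty)$:
\[
\dim\cO(\sM^{\alpha'})_{\beta,d}\le\dim\cO(Z^\infty)_{\beta,d}\qquad\text{for all }\alpha'.
\]
By Lemma \ref{dense}, $\psi_{\alpha'}$ is bijective in bidegree $(\beta,d)$ for large $\alpha'$. Hence $\psi_\alpha$ is surjective in this bidegree. Its image thus contains all $M_\beta(p)$ with $\beta\le\alpha$, and these generate $\cA^+$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
\begin{proof}
a) Lemma \ref{onto} shows that (i) implies (ii). Clearly (ii) implies (iii), and (iii) implies (i) by Lemma \ref{imag}. The last assertion holds because $\g$ has no imaginary roots exactly in finite type \cite[Theorem 5.6]{K2}.

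b) Suppose that no $\gamma_k$ is $\ge$ an imaginary positive root. By a), each map $\sM^{\gamma_k}\to\QM^{\gamma_k}_{\mathrm{red}}$ is an isomorphism. Passing to the reduced scheme commutes with \'etale base change and with products over $\C$. So by Lemma \ref{fiber} and \'etale descent, $\phi$ is an isomorphism over a neighborhood of $y$. In the other case, some $Y^{\gamma_k}$ has positive dimension by Lemma \ref{imag}. All the $Y^{\gamma_k}$ are nonempty, so $\dim\phi^{-1}(y)>0$ by Lemma \ref{fiber}.
\end{proof}

\begin{thebibliography}{KWWY}
\bibitem[BF]{BF} A. Braverman, M. Finkelberg, \emph{Semi-infinite Schubert varieties and quantum K-theory of flag manifolds}, J. Amer. Math. Soc. 27 (2014), 1147--1168.
\bibitem[BFG]{BFG} A. Braverman, M. Finkelberg, D. Gaitsgory, \emph{Uhlenbeck spaces via affine Lie algebras}, in: The unity of mathematics, Progr. Math. 244, Birkh\"auser, 2006; arXiv:math/0301176.
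\bibitem[BFN1]{BFN1} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018), 1071--1147.
\bibitem[BFN2]{BFN2} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Coulomb branches of 3d $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, Adv. Theor. Math. Phys. 23 (2019), 75--166.
\bibitem[D]{D} Z. Dong, \emph{Loop Grassmannian of quivers and Compactified Coulomb branch of quiver gauge theory with no framing}, arXiv:2408.05458.
\bibitem[F]{F} M. Finkelberg, \emph{Double affine Grassmannians and Coulomb branches of 3d $\mathcal N=4$ quiver gauge theories}, Proc. ICM 2018; arXiv:1712.03039.
\bibitem[FKMM]{FKMM} M. Finkelberg, A. Kuznetsov, N. Markarian, I. Mirkovi\'c, \emph{A note on a symplectic structure on the space of $G$-monopoles}, Comm. Math. Phys. 201 (1999), 411--421.
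\bibitem[FM]{FM} M. Finkelberg, I. Mirkovi\'c, \emph{Semi-infinite flags I. Case of global curve $\mathbb P^1$}, Amer. Math. Soc. Transl. Ser. 2, 194 (1999), 81--112.
\bibitem[FR]{FR} M. Finkelberg, L. Rybnikov, \emph{Quantization of Drinfeld Zastava in type A}, J. Eur. Math. Soc. 16 (2014), 235--271.
\bibitem[H]{H} J. Hua, \emph{Counting representations of quivers over finite fields}, J. Algebra 226 (2000), 1011--1033.
\bibitem[JN]{JN} S. Jindal, A. Negu\c{t}, \emph{The loop-nilpotent cohomological Hall algebra}, arXiv:2607.23544.
\bibitem[K1]{K1} V. Kac, \emph{Root systems, representations of quivers and invariant theory}, Lecture Notes in Math. 996, Springer, 1983, 74--108.
\bibitem[K2]{K2} V. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.
\bibitem[KWWY]{KWWY} J. Kamnitzer, B. Webster, A. Weekes, O. Yacobi, \emph{Yangians and quantizations of slices in the affine Grassmannian}, Algebra Number Theory 8 (2014), 857--893.
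\bibitem[MYZ]{MYZ} I. Mirkovi\'c, Y. Yang, G. Zhao, \emph{Loop Grassmannians of quivers and affine quantum groups}, arXiv:1810.10095.
\bibitem[MW1]{MW1} D. Muthiah, A. Weekes, \emph{Fundamental monopole operators and embeddings of Kac--Moody affine Grassmannian slices}, Int. Math. Res. Not. (2024).
\bibitem[MW2]{MW2} D. Muthiah, A. Weekes, \emph{Coulomb branches, quantized zastavas, Kac polynomials, and shuffle algebras}, arXiv:2607.24711.
\end{thebibliography}

\end{document}
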